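\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\makeatletter
\renewcommand\subsection{\@startsection{subsection}{2}{\z@}%
  {-3.25ex plus-1ex minus-.2ex}{-.1em}{\normalfont\large\bfseries}}
\makeatother
\numberwithin{equation}{section}
\newtheorem*{fact}{Fact}
\newtheorem*{thm}{Theorem}
\newtheorem*{prop}{Proposition}
\newtheorem*{lemma}{Lemma}
\newcommand{\ep}{\varepsilon}
\newcommand{\cU}{\mathcal U}
\newcommand{\cW}{\mathcal W}
\newcommand{\cL}{\mathcal L}
\newcommand{\cK}{\mathcal K}
\newcommand{\bA}{\mathbf A}
\newcommand{\bB}{\mathbf B}
\newcommand{\Lip}{\operatorname{Lip}}

\title{Asymptotic $l_p$ spaces and coarse rigidity\\
without superreflexivity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $1<p<\infty$, $p\ne2$. It is shown that a Banach space which is
coarsely equivalent, or uniformly homeomorphic, to
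$(\sum_n l_\infty^n)_{l_p}$ is linearly isomorphic to it. These appear
to be the first non-superreflexive spaces known to be determined by
their uniform structure. The proof replaces differentiation of a map by
stabilization of the norms of its components.
\end{abstract}

\section{Introduction}

An infinite-dimensional Banach space carries two kinds of
finite-dimensional information. Its local structure consists of all its
finite-dimensional subspaces. Its asymptotic structure consists of those
which can be built one vector at a time, each vector being taken far
beyond the preceding ones. Milman and Tomczak-Jaegermann [M-T.93] singled
out the spaces whose asymptotic structure is that of $l_p$, and they
stressed how little this condition has in common with the local theory.
(For the coordinate-free notion see [M-M-T.95].)

In this paper we consider the spaces for which the two structures are as
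far apart as possible. We show that they can be recovered, up to
isomorphism, from their large distances alone.

\subsection{}\label{known}
All spaces are real. A map $F:Y\to X$ is {\em coarse Lipschitz\/} if
$\|Fy-Fy'\|\le L\|y-y'\|+c$ for some constants $L,c$ and all $y,y'$. We
call $Y$ a {\em coarse Lipschitz retract\/} of $X$ if there are coarse
Lipschitz maps $F:Y\to X$ and $G:X\to Y$ with $\sup_y\|GFy-y\|<\infty$.
If also $\sup_x\|FGx-x\|<\infty$, the spaces are {\em coarsely
equivalent}. Uniformly homeomorphic spaces are coarsely equivalent.

Few spaces are known to be isomorphic to all their uniform homeomorphs.
The principal examples are:
\begin{description}
\item[(i)] Hilbert space (Enflo [E.70]);
\item[(ii)] $l_p$ for $1<p<\infty$ (Johnson, Lindenstrauss and
Schechtman [J-L-S.96]), and finite sums of such spaces with exponents
different from $2$ ([J-L-S.96], Kalton and Randrianarivony [K-R.08]);
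\item[(iii)] $(\sum_n l_r^n)_{l_p}$ for $1<p,r<\infty$, when
$r<\min(p,2)$ or $r>\max(p,2)$ (Kalton [K.13a]).
\end{description}
Accounts of the subject are given in [Be-L.00] and [B-L.25].

\subsection{}\label{why}
All these spaces are superreflexive, and there is a reason for it. A
coarse equivalence induces a Lipschitz equivalence of ultrapowers, and
linear operators are obtained by differentiating the latter [H-M.82]. But
an ultrapower has the Radon--Nikod\'ym property only if the space is
superreflexive. Outside this class even reflexivity may be lost under a
uniform homeomorphism (Ribe [R.84]). Nor does a good asymptotic structure
suffice by itself: for $p\ne2$, $l_p$ has subspaces which are uniformly
homeomorphic and not isomorphic [K.13b].

\subsection{}\label{main}
For $1<p<\infty$ let
$$X_p=\Bigl(\sum_{n=1}^\infty l_\infty^n\Bigr)_{l_p}.$$
Every Banach space is finitely representable in $X_p$. On the other hand,
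for $x\in X_p$ and every weakly null sequence $\{x_n\}$,
\begin{equation}\label{mp}
\|x+x_n\|^p-\|x_n\|^p\longrightarrow\|x\|^p,
\end{equation}
so the $\beta$- and $\delta$-moduli used in [M-T.93] are the same for
$X_p$ as for $l_p$. Our main result is the following.

\begin{thm}
Let $1<p<\infty$, $p\ne2$. Every Banach space coarsely equivalent to
$X_p$ is linearly isomorphic to $X_p$. In particular, $X_p$ is determined
by its uniform structure.
\end{thm}

The closest earlier result is (iii), of which this is the endpoint
$r=\infty$. We know of no earlier example of a non-superreflexive space
determined by its uniform structure.

\subsection{}\label{retract}
The theorem will follow from a statement about retracts.

\begin{thm}
Let $1<p<\infty$, $p\ne2$. A Banach space is a coarse Lipschitz retract
of $X_p$ if and only if it is isomorphic to a complemented subspace of
$X_p$.
\end{thm}

In~\ref{tsirelson} we prove the same for Tsirelson's original space
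$T^*$, the basic example of a reflexive asymptotic $c_0$ space.

The new step is in Section~\ref{linearization}. A map into $X_p$ need not
be close to an affine map on any large ball. Nevertheless, on a suitable
large ball the {\em norms\/} of the increments of its components are
essentially dominated by seminorms. Since $l_\infty^n$ is injective, the
map then factors through a linear one, and this serves as well as a
derivative. The first observation is a large-scale relative of
Kirchheim's metric differentiation [Ki.94]. Injectivity was used in a
similar spirit, for $\cL_\infty$-spaces, in [H-M.82]. The remainder of
the proof follows the general plan of [J-L-S.96] and [K.13a], with
arguments which require neither type nor cotype.

We do not settle the case $p=2$, nor whether $T^*$ is determined by its
coarse structure. The problem of bounded distortions, which motivated
[M-T.93], is not addressed here.

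\section{Preliminaries}

\subsection{}\label{notation}
Standard facts of the linear theory can be found in [L-T.77]. Throughout,
$1<p<\infty$, $1/p+1/q=1$, and $\cU$ is a free ultrafilter on
$\mathbb N$. We regard an element of an $l_p$-sum of $l_\infty$-spaces as
a matrix, and call its components {\em rows}. A {\em box\/} is a space of
the form $l_p^N(l_\infty^M)$.

Every $l_p$-sum of a sequence of boxes is isometric to a complemented
subspace of $X_p$. In particular this is true of $l_p(X_p)$. By
Pe\l czy\'nski's decomposition method, $X_p$ is isomorphic to $l_p(X_p)$,
and hence to each of its complemented subspaces which contains a
complemented copy of $X_p$.

\subsection{}\label{setting}
Until Section~\ref{last} we fix a coarse Lipschitz retract $Y$ of $X_p$,
maps $F$ and $G$ as in~\ref{known}, and constants $L,c\ge1$ such that
\begin{equation}\label{FG}
\begin{gathered}
\|Fy-Fy'\|\le L\|y-y'\|+c,\qquad \|Gx-Gx'\|\le L\|x-x'\|+c,\\
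\|GFy-y\|\le c.
\end{gathered}
\end{equation}
Then $Y$ is separable, since it has a countable net, and
\begin{equation}\label{below}
\|y-y'\|\le L\|Fy-Fy'\|+3c.
\end{equation}
A coarse Lipschitz map satisfying an inequality of this form is called a
{\em coarse Lipschitz embedding}.

\subsection{}\label{facts}
We use four results of the nonlinear theory. In the last one,
$[\mathbb M]^k$ is the set of increasing $k$-tuples from
$\mathbb M\subset\mathbb N$, with the metric
$d(\bar n,\bar m)=|\{j: n_j\ne m_j\}|$.

\begin{fact}\
\begin{description}
\item[(a)] {\rm([B-K-L.10])} A Banach space which coarse Lipschitz embeds
into a reflexive asymptotically uniformly smooth space, such as $X_p$, is
reflexive.
\item[(b)] {\rm([R.76], [H-M.82])} If $Z_1$ coarse Lipschitz embeds into
$Z_2$, then the finite-dimensional subspaces of $Z_1$ embed linearly into
$Z_2$ with uniformly bounded distortion.
\item[(c)] {\rm([L.64]; [Be-L.00], Theorem 7.2)} Let $\Psi$ be a
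Lipschitz map from a Banach space $Z$ into a reflexive space, which is
linear on a subspace $Z_0$. Then $\Psi|_{Z_0}$ has a linear extension to
$Z$ of norm at most $\Lip\Psi$.
\item[(d)] {\rm([K-R.08], Theorem 4.2)} For every Lipschitz map
$f:[\mathbb N]^k\to X_p$ and every $\ep>0$ there is an infinite set
$\mathbb M$ such that $f([\mathbb M]^k)$ has diameter at most
$2k^{1/p}\Lip f+\ep$.
\end{description}
\end{fact}

By (a), our space $Y$ is reflexive.

\subsection{}\label{extension}
Injectivity enters through the following familiar formula. Let
$\{\xi_a\}$ be a finite family in a Banach space $Z$, and let
$\phi(a)\in l_\infty^n$ satisfy
$\|\phi(a)-\phi(b)\|_\infty\le\|\xi_a-\xi_b\|+e$ for all $a,b$. Then
$$H(\xi)_s=\min_a\bigl(\phi(a)_s+\|\xi-\xi_a\|\bigr),
\qquad s=1,\ldots,n,$$
defines a $1$-Lipschitz map $H:Z\to l_\infty^n$ with
$\|H(\xi_b)-\phi(b)\|_\infty\le e$ for all $b$.

\section{Stabilization and linearization}\label{linearization}

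In this section $p=2$ is allowed. Our goal is Proposition~\ref{boxes},
which says that the identity of $Y$ factors approximately through boxes.

\subsection{}\label{smoothing}
Let $E\subset Y$ be a subspace of finite dimension $d$. Let $\kappa_R$ be
the indicator function of $RB_E$, normalized to have integral one, and
write $g^R=g*\kappa_R$ for a function $g$ on $E$. Comparing volumes we get
$\|\kappa_R(\cdot-v)-\kappa_R\|_1\le2d\|v\|/R$. Thus for bounded
measurable $g$,
\begin{equation}\label{lip}
\Lip g^R\le (2d/R)\sup\|g\|.
\end{equation}
The first lemma is essentially due to Begun [B.99].

\begin{lemma}
There is a $C^1$ map $f:E\to X_p$ such that $\Lip f\le2L$ and
$\sup_E\|f-F\|<\infty$.
\end{lemma}

\begin{proof}
Interpolate $F$ affinely on the simplices of a periodic triangulation of
$E$. This gives a map $f_0$ with some Lipschitz constant $L_0$ and with
$c_0=\sup_E\|f_0-F\|<\infty$. Let $f=f_0^R$. It is at a bounded distance
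from $F$, and by (\ref{lip}) its derivative $Df=(Df_0)^R$ is
$(2dL_0/R)$-Lipschitz. For a unit vector $u\in E$ and $t>0$,
$$\|Df(x)u\|\le\frac{\|f(x+tu)-f(x)\|}{t}+\frac{2dL_0t}{R}
\le L+\frac{c+2c_0}{t}+\frac{2dL_0t}{R}.$$
Take $t$ large and then $R$ large.
\end{proof}

\subsection{}\label{stabilization}
Averages of a bounded function with values in a uniformly convex space
stabilize on some large balls.

\begin{lemma}
Let $U$ be uniformly convex, let $g:E\to U$ be bounded and continuous,
and let $K,\eta>0$. There are arbitrarily large $R$ for which some
$x_0\in E$ satisfies
$$\|g^R(x)-g^R(x_0)\|\le\eta\qquad\text{whenever}\quad\|x-x_0\|\le KR.$$
\end{lemma}

\begin{proof}
Assume $\sup\|g\|\le1$. Let $\alpha(R)=\sup\|g^R\|$ and
$\alpha=\liminf_{R\to\infty}\alpha(R)$. The assertion is clear if
$\alpha=0$, so let $\alpha>0$. Fix an $(\eta/4d)$-net $v_1=0,\ldots,v_J$
of $KB_E$, and let $\ep>0$.

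Choose $R$, as large as we wish, with $\alpha(R)\le\alpha+\ep$. Then
choose $T\ge2d(K+1)R/\ep$, a point $x_1$ and a norm one functional
$\varphi$ such that $\varphi(g^T(x_1))>\alpha-\ep$. The mean of
$g^R(\cdot+Rv_j)$ over the ball $x_1+TB_E$ equals $(g^T)^R(x_1+Rv_j)$. By
(\ref{lip}) this is within $\ep$ of $g^T(x_1)$. The function
$\psi=\alpha+\ep-\varphi\circ g^R$ is non-negative, and we have shown that
each $\psi(\cdot+Rv_j)$ has mean at most $3\ep$ over this ball. Hence
$\sum_j\psi(x_0+Rv_j)\le3J\ep$ for some $x_0$.

All the vectors $g^R(x_0+Rv_j)$ then lie in the slice
$$\{u:\ \|u\|\le\alpha+\ep,\ \varphi(u)\ge\alpha+\ep-3J\ep\}.$$
By uniform convexity its diameter is at most $\eta/2$ when $\ep$ is
small enough, whatever $\varphi$ is. We pass from the net to the whole
ball by (\ref{lip}).
\end{proof}

\subsection{}\label{local}
We cannot apply this lemma to $Df$, because $X_p$ has no uniformly convex
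renorming. We apply it instead to the sequence of norms of the rows of
$Df$. Let $W=l_p(l_\infty)$.

\begin{lemma}
Let $V\subset Y$ be a finite set containing $0$, let $E$ be its span, and
let $\ep>0$. There are a linear operator $A:E\to W$ with $\|A\|\le2L$ and
a map $\Psi:W\to Y$ such that
\begin{align*}
\|\Psi\xi-\Psi\xi'\|&\le L\|\xi-\xi'\|+\ep&&\text{for }\xi,\xi'\in W,\\
\|\Psi Ab-b\|&\le\ep&&\text{for }b\in V.
\end{align*}
\end{lemma}

\begin{proof}
Take $f$ from Lemma~\ref{smoothing}, with rows $f_n:E\to l_\infty^n$, and
let $c_1=\sup_E\|f-F\|$. The function
$$g(x)=\bigl(\|Df_n(x)(a-b)\|_\infty\bigr)_{a,b\in V,\ n\in\mathbb N}$$
is bounded and continuous with values in $l_p(V\times V\times\mathbb N)$.
Let $\tau,\eta>0$. Apply Lemma~\ref{stabilization} with
$K=\tau\max_{a\in V}\|a\|$ to get $R$ and $x_0$, and put $t=\tau R$.

The formula
$$N_n(u)=\int_E\|Df_n(x_0+y)u\|_\infty\,\kappa_R(y)\,dy$$
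defines seminorms on $E$, and by Minkowski's inequality
$(\sum_nN_n(u)^p)^{1/p}\le2L\|u\|$. Choose linear maps
$A_n:E\to l_\infty$ with $\|A_nu\|_\infty=N_n(u)$, and let $A=(A_n)_n$.

For $a\in V$ set $\phi(a)=t^{-1}(f^R(x_0+ta)-f^R(x_0))$. We integrate the
derivative of $f^R$ along the segment $z(s)=x_0+t(b+s(a-b))$, which lies
in $x_0+KRB_E$. Since $g^R(x_0)_{a,b,n}=N_n(a-b)$, this gives
$$\|\phi_n(a)-\phi_n(b)\|_\infty\le\int_0^1g^R(z(s))_{a,b,n}\,ds
\le N_n(a-b)+e_{a,b,n},$$
where $e_{a,b,n}\ge0$ and $(\sum_ne_{a,b,n}^p)^{1/p}\le\eta$ for each pair
$a,b$.

Apply~\ref{extension} in each row, with $\xi_a=A_na$ and with
$e=\sum_{a,b}e_{a,b,n}$, to obtain $1$-Lipschitz maps
$H_n:l_\infty\to l_\infty^n$. As $0\in V$, the sequence $(H_n(0))_n$
belongs to $X_p$. So these maps combine into a $1$-Lipschitz map
$H:W\to X_p$, and $\|HAb-\phi(b)\|\le|V|^2\eta$ for $b\in V$. Define
$$\Psi\xi=t^{-1}\Bigl(G\bigl(f^R(x_0)+tH\xi\bigr)-x_0\Bigr).$$
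Then $\|\Psi\xi-\Psi\xi'\|\le L\|\xi-\xi'\|+c/t$. For $b\in V$ the point
$f^R(x_0)+tHAb$ is within $t|V|^2\eta+2LR+c_1$ of $F(x_0+tb)$. Therefore,
by (\ref{FG}),
$$\|\Psi Ab-b\|\le L|V|^2\eta+2L^2/\tau+(Lc_1+2c)/t.$$
It remains to take $\eta$ small, $\tau$ large, and then $R$ large.
\end{proof}

\subsection{}\label{discretization}
We shall need the uniform approximation property of $W$, in the following
form. The argument is a variant of the one in [P-R.75].

\begin{lemma}
For every $m$ and $\ep>0$ there is a box $W_0$ with this property. For
any $w_1,\ldots,w_m\in B_W$ there are linear contractions $P:W\to W_0$ and
$Q:W_0\to W$ such that $\|QPw_i-w_i\|\le\ep$ for all $i$. The same is
true with the ultrapower $W_\cU$ in place of $W$.
\end{lemma}

\begin{proof}
Divide $[-1,1]^m$ into cells $1,\ldots,M$ of $l_\infty$-diameter at most
$\eta=\ep m^{-1/p}$. Let $\rho_n=\max_i\sup_s|w_i(n,s)|$, so that
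$\sum\rho_n^p\le m$. We discard the rows with $\rho_n=0$. Let $j(n,s)$ be
the cell containing $(w_i(n,s)/\rho_n)_{i\le m}$, and let
$\Gamma_n=\{j(n,s):s\in\mathbb N\}$. For $j\in\Gamma_n$ pick $s(n,j)$ with
$j(n,s(n,j))=j$. For $\Gamma\subset\{1,\ldots,M\}$ let
$r_\Gamma=(\sum_{\Gamma_n=\Gamma}\rho_n^p)^{1/p}$.

Let $W_0$ have rows indexed by the sets $\Gamma$ and columns indexed by
the cells. Put
$$(Pw)(\Gamma,j)=r_\Gamma^{1-p}\sum_{\Gamma_n=\Gamma}
\rho_n^{p-1}\,w(n,s(n,j))$$
if $j\in\Gamma$ and $r_\Gamma>0$, and $0$ otherwise. Put
$$(Q\xi)(n,s)=\rho_n\,r_{\Gamma_n}^{-1}\,\xi(\Gamma_n,j(n,s)).$$
Both are contractions, the first by H\"older's inequality. The number
$(QPw_i)(n,s)/\rho_n$ is an average of $i$th coordinates of points in the
cell $j(n,s)$. Thus $|QPw_i-w_i|\le\eta\rho_n$ in the $n$th row, which
gives the estimate. Since $W_0$ depends only on $m$ and $\ep$, the
statement passes to $W_\cU$.
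\end{proof}

\subsection{}\label{boxes}
We can now produce linear operators in both directions.

\begin{prop}
There are boxes $W_k$ and operators $A_k:Y\to W_k$ and $B_k:W_k\to Y$,
with $\|A_k\|\le2L$ and $\|B_k\|\le L$, such that both $R_k=B_kA_k$ and
$R_k^*$ converge strongly to the identity.
\end{prop}

\begin{proof}
Take an increasing sequence of finite sets $V_k\ni0$ with dense union in
$Y$. Let $A^{(k)}$ and $\Psi^{(k)}$ be given by Lemma~\ref{local} for
$V_k$ and $\ep=1/k$. The formula $\tilde Ay=(A^{(k)}y)_k$ defines an
operator on a dense subspace, and so $\tilde A:Y\to W_\cU$ with
$\|\tilde A\|\le2L$. Since $Y$ is reflexive and
$\|\Psi^{(k)}0\|\le1/k$, we may define
$$\tilde\Psi\bigl((\xi_k)_k\bigr)
=\text{weak-}\lim_\cU\Psi^{(k)}\xi_k.$$
This map is $L$-Lipschitz on $W_\cU$, and $\tilde\Psi\tilde A=I_Y$. By
Fact~\ref{facts}(c) there is an operator $\tilde B:W_\cU\to Y$ with
$\|\tilde B\|\le L$ and $\tilde B\tilde A=I_Y$.

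By Lemma~\ref{discretization}, a sequence of operators of the form
$(\tilde BQ)(P\tilde A)$ converges strongly to $I_Y$. By reflexivity their
adjoints converge in the weak operator topology. By Mazur's theorem,
suitable convex combinations converge strongly together with their
adjoints. Finally, a convex combination $\sum\lambda_jB_jA_j$ of operators
factoring through boxes $W_j$ factors through $(\sum W_j)_{l_p}$, by the
maps $y\mapsto(\lambda_j^{1/p}A_jy)$ and
$(\xi_j)\mapsto\sum\lambda_j^{1/q}B_j\xi_j$. These satisfy the same norm
bounds, and after adding zero entries the middle space is a box.
\end{proof}

\section{Spaces coarsely equivalent to $X_p$}

\subsection{}\label{estimates}
Let $1<r<\infty$. An equivalent norm $|\cdot|$ on a space $(Z,\|\cdot\|)$
satisfies an {\em upper $r$-estimate\/} if there is $C$ such that
$$\limsup_n\bigl(|z+z_n|^r-C\|z_n\|^r\bigr)\le|z|^r$$
for every $z\in Z$ and every weakly null sequence $\{z_n\}$. It satisfies
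a {\em lower $r$-estimate\/} if there is $\gamma>0$ such that, for all such
$z$ and $\{z_n\}$,
$$\liminf_n\bigl(|z+z_n|^r-\gamma\|z_n\|^r\bigr)\ge|z|^r.$$
These are power type bounds for the $\delta$- and $\beta$-moduli. The
following proposition will be proved in Section~\ref{inequalities}.

\begin{prop}
Let $p\ne2$. Then $Y$ has an equivalent norm with an upper $p$-estimate,
and $Y^*$ has an equivalent norm with an upper $q$-estimate.
\end{prop}

\subsection{}\label{proof_retract}
We first deduce the theorems from it.

\begin{proof}[Proof of Theorem~\ref{retract}]
A complemented subspace is obviously a coarse Lipschitz retract. For the
converse, take $R_k=B_kA_k$ from Proposition~\ref{boxes} and let $|\cdot|$
be a norm on $Y$ with an upper $p$-estimate.

There is a constant $C_1$ with the following property. For every compact
set $\cK\subset Y$ and every $\ep>0$ there is $k_0$ such that
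\begin{equation}\label{tail}
|x+(R_l-R_k)u|^p\le|x|^p+C_1\|u\|^p+\ep
\end{equation}
for $x\in\cK$, $\|u\|\le1$ and $k,l\ge k_0$. Indeed, $R_k^*$ converges
strongly, so any sequence of vectors $(R_l-R_k)u$ with $\|u\|\le1$ and
$k,l\to\infty$ is weakly null. A sequence of counterexamples with
$C_1=C(4L^2)^p$ would thus contradict the upper estimate. In the same way
the operators $R_k^*$ satisfy the analogue of (\ref{tail}) in $Y^*$, with
exponent $q$.

We select a subsequence inductively and denote it again by $\{R_n\}$. Its
$n$th term is taken beyond the index $k_0$ corresponding to $\ep=2^{-n}$
and $\cK_n=\sum_{j<n}R_jB_Y$, and beyond the analogous index for $Y^*$.
Since the operators have finite rank, we may also require that
$$\|R_nR_j-R_j\|\le\ep_n\quad\text{and}\quad
\|R_jR_n-R_j\|\le\ep_n\qquad\text{for }j<n,$$
where $\sum\ep_n$ is as small as we please. Put $R_0=R_{-1}=0$ and
$$D_n=R_n-R_{n-1},\qquad S_n=R_{n+1}-R_{n-2}\qquad(n\ge1).$$
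Then $\|R_{n+1}D_n-D_n\|\le2\ep_{n+1}$, and
$\|R_{n-2}D_n\|\le\ep_n+\ep_{n-1}$ for $n\ge3$. So we may assume that
\begin{equation}\label{close}
\sum_n\|S_nR_{n+1}D_n-D_n\|<1.
\end{equation}

Let $\{y_n\}$ be a finite sequence with $\sum\|y_n\|^p\le1$. For $n\ge3$,
the sum of the vectors $S_jy_j$ over $3\le j<n$, $j\equiv n\pmod4$,
belongs to $\cK_{n-2}$. Hence (\ref{tail}) applies when we add $S_ny_n$.
By induction the sum over each residue class has $|\cdot|$-norm at most
$(C_1+1)^{1/p}$. Adding the four classes and the terms $n=1,2$, we get a
constant $C_2$ such that always
\begin{equation}\label{upper}
\Bigl\|\sum_nS_ny_n\Bigr\|\le C_2\Bigl(\sum_n\|y_n\|^p\Bigr)^{1/p}.
\end{equation}
The same argument in $Y^*$, with residues modulo $2$, gives
$\|\sum D_n^*y_n^*\|\le C_3(\sum\|y_n^*\|^q)^{1/q}$. By duality,
\begin{equation}\label{lower}
\Bigl(\sum_n\|D_ny\|^p\Bigr)^{1/p}\le C_3\|y\|.
\end{equation}

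Let $Z=(\sum_nW_{n+1})_{l_p}$. By (\ref{lower}) and (\ref{upper}) the maps
$$y\mapsto(A_{n+1}D_ny)_n\qquad\text{and}\qquad
(\xi_n)_n\mapsto\sum_nS_nB_{n+1}\xi_n$$
are bounded operators $Y\to Z$ and $Z\to Y$. Since $\sum D_n=I_Y$
strongly, (\ref{close}) shows that their composition is invertible. So
$Y$ is isomorphic to a complemented subspace of $Z$, and hence of $X_p$.
\end{proof}

\subsection{}\label{proof_main}
Only now do we use that $X_p$ also embeds into $Y$.

\begin{proof}[Proof of Theorem~\ref{main}]
By Theorem~\ref{retract} we may regard $Y$ as a complemented subspace of
$X_p$. By Fact~\ref{facts}(b) there is $K$ such that $Y$ contains a
$K$-isomorphic copy of every $l_\infty^N$.

Let $Q_m$ be the projection of $X_p$ onto its first $m$ rows. Fix $m$ and
$n$, and let $e_1,\ldots,e_N$ be the basis of such a copy. If $N$ is
large, compactness provides $n$ disjoint pairs $\{i,j\}$ for which
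$\|Q_m(e_i-e_j)\|$ is as small as we wish. The differences $e_i-e_j$ span
a $K$-isomorphic copy of $l_\infty^n$ on which $Q_m$ has arbitrarily small
norm.

By induction we find subspaces $E_n\subset Y$, $K$-isomorphic to
$l_\infty^n$, and integers $m_0<m_1<\cdots$, such that
$P_n=Q_{m_n}-Q_{m_{n-1}}$ satisfies $\|(I-P_n)|_{E_n}\|\le\ep_n$. Here
$\sum\ep_n$ is as small as we please. The space $P_nE_n$ is
$2K$-isomorphic to $l_\infty^n$, so it is $2K$-complemented in $P_nX_p$.
Thus the spaces $P_nE_n$ span a complemented copy of $X_p$ in $X_p$. By
the principle of small perturbations, so do the spaces $E_n$. The
conclusion follows from~\ref{notation}.
\end{proof}

\section{Inequalities for the asymptotic moduli}\label{inequalities}

We prove Proposition~\ref{estimates}. As in the theorem of Johnson and
Odell on subspaces of $L_p$ [J-O.74], the idea is to exclude Hilbertian
behaviour, which forces weakly null sequences to peak on small sets of
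rows. The obstruction is different for $p<2$ and for $p>2$.

\subsection{}\label{midpoint}
For $p<2$ we use the midpoint argument of Enflo and Bourgain
(see [Be-L.00], Chapter 10), iterated in the manner of [K.13a]. For
$v\in Y$ and $t>0$ let
$$\sigma_t(v)=\sup_{x\in Y}t^{-1}\|F(x+tv)-F(x)\|\le L\|v\|+c/t.$$

\begin{lemma}
Let $v\in Y$ and let $\{v_n\}$ be weakly null with $\|v_n\|\ge\theta$. If
$t\theta\ge12c$, then
$$\liminf_n\,\max_\pm\,\sigma_{t/2}(v\pm v_n)^p
\ge\sigma_t(v)^p+(\theta/4L)^p.$$
\end{lemma}

\begin{proof}
Fix $x\in Y$ and let $m_n=x+(t/2)(v+v_n)$. Every subsequence has a
further one along which $F(m_n)=z+z_n$, with $\{z_n\}$ weakly null and
$\|z_n\|\to\zeta$. Since $\liminf_j\|m_n-m_j\|\ge t\theta/2$ for every
$n$, (\ref{below}) gives $t\theta/2\le2L\zeta+3c$. So
$\zeta\ge t\theta/8L$.

For one of the points $x'\in\{x,x+tv\}$ we have
$\|z-F(x')\|\ge\frac12\|F(x+tv)-F(x)\|$. By (\ref{mp}),
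$$\|F(m_n)-F(x')\|^p\longrightarrow\|z-F(x')\|^p+\zeta^p.$$
Now $m_n-x=(t/2)(v+v_n)$ and $x+tv-m_n=(t/2)(v-v_n)$. Divide by $(t/2)^p$
and take the supremum over $x$.
\end{proof}

\subsection{}\label{small_p}
We iterate this inequality along a bounded martingale.

\begin{lemma}
If $p<2$, every operator $S$ from $Y^*$ into an $L_1$-space is compact.
\end{lemma}

\begin{proof}
As $Y^*$ is separable, we may assume that the range space is a separable
$L_1(\lambda)$, with $\lambda$ a probability. Then $S^*$ maps
$L_\infty(\lambda)$ into $Y$. Suppose that $\{y_n^*\}\subset B_{Y^*}$ is
weakly null and that $f_n=Sy_n^*$ satisfies $\|f_n\|_1\ge\delta>0$.
Passing to a subsequence, let $\operatorname{sign}f_n\to g$ weak$^*$, and
put $g_n=(\operatorname{sign}f_n-g)/2$. Then $|g_n|\le1$, $g_n\to0$
weak$^*$, and $\liminf\int f_ng_n\ge\delta/2$. The $f_n$ are uniformly
integrable. Hence there is $\beta>0$ such that
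$\int|f_n|h^2\le\delta/8$ for all $n$, whenever $|h|\le1$ and
$\int h^2\le\beta$.

Let $h$ be such a function, let $0<\eta\le1/2$, and consider
$$h_n^\pm=h\pm\eta\,g_n(1-h^2).$$
We have $|h_n^\pm|\le1$, and $\int(h_n^\pm)^2\le\int h^2+2\eta^2$ for
large $n$. The vectors $v_n=\eta S^*(g_n(1-h^2))$ are weakly null, and
$\|v_n\|\ge y_n^*(v_n)\ge\eta\delta/4$ for large $n$. So if
$t\ge48c/\eta\delta$, Lemma~\ref{midpoint} provides $h'$ with
$$|h'|\le1,\qquad\int h'^2\le\int h^2+2\eta^2,$$
$$\sigma_{t/2}(S^*h')^p\ge\sigma_t(S^*h)^p+(\eta\delta/20L)^p.$$

Given a large integer $k$, take $\eta=(\beta/2k)^{1/2}$ and
$t_0=c+48c/\eta\delta$. Starting from $h=0$ and $t=2^kt_0$ we can make $k$
such steps. The final function $h$ satisfies
$$k(\eta\delta/20L)^p\le\sigma_{t_0}(S^*h)^p\le(L\|S\|+1)^p.$$
The left hand side is a positive multiple of $k^{1-p/2}$, a contradiction.
\end{proof}

\subsection{}\label{large_p}
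For $p>2$ the argument is that of [K-R.08].

\begin{lemma}
If $p>2$, every operator $S$ from $Y$ into a Hilbert space is compact.
\end{lemma}

\begin{proof}
Otherwise there are $y_n\in B_Y$ and $\delta>0$ such that
$\|\sum a_nSy_n\|\ge\delta(\sum a_n^2)^{1/2}$ for all finite sequences
$\{a_n\}$. The map $\bar n\mapsto F(y_{n_1}+\cdots+y_{n_k})$ is
$(2L+c)$-Lipschitz on $[\mathbb N]^k$. Apply Fact~\ref{facts}(d) and take
two disjoint $k$-tuples from $\mathbb M$. With (\ref{below}) we get
$$\delta\sqrt{2k}\le\|S\|\bigl(3L(2L+c)k^{1/p}+3c\bigr),$$
which fails for large $k$.
\end{proof}

\subsection{}\label{peaks}
Let $W_k=l_p^{N_k}(l_\infty^{M_k})$, $A_k$ and $B_k$ be as in
Proposition~\ref{boxes}, and form the ultraproducts
$$\cW=(W_k)_\cU,\qquad\cW'=(W_k^*)_\cU,\qquad\cL=(l_1^{N_kM_k})_\cU.$$
The last of these is an $L_1$-space. Elements of all three are represented
by sequences of matrices. We fix representatives and perform all
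operations on them entrywise. Thus multiplication maps $\cW\times\cW'$
contractively into $\cL$, and summation of the entries gives a pairing
$\langle z,z'\rangle$. Each element of $\cW$ or $\cW'$ is normed by an
element of the unit ball of the other space.

Define $\bA:Y\to\cW$ and $\bB:Y^*\to\cW'$ by $\bA y=(A_ky)_k$ and
$\bB y^*=(B_k^*y^*)_k$. Then $\|\bA\|\le2L$, $\|\bB\|\le L$, and
$$\langle\bA y,\bB y^*\rangle=y^*(y).$$
In particular both operators are isomorphic embeddings. Call $w\in\cW$
{\em flat\/} if it is non-negative and has a constant value $w_i$ in each
row $i$.

\begin{lemma}
Let $p\ne2$. If $\{y_n\}\subset Y$ and $\{y_n^*\}\subset Y^*$ are weakly
null and $w$ is flat, then
$$\bigl\langle\,|\bA y_n|\wedge w,\ |\bB y_n^*|\,\bigr\rangle
\longrightarrow0.$$
\end{lemma}

\begin{proof}
Define $S:Y^*\to\cL$ by $Sy^*=w\cdot\bB y^*$. Let
$g_n=(|\bA y_n|\wedge w)/w$, where $0/0=0$. Then $0\le g_n\le1$, and the
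quantity in question is $\|g_nSy_n^*\|$. For $p<2$ it tends to zero by
Lemma~\ref{small_p}.

Let $p>2$ and $\ep>0$. The sequence $\{Sy_n^*\}$ is relatively weakly
compact in $\cL$. By the Dunford--Pettis criterion there is $e\ge0$ in
$\cL$ with $\|(|Sy_n^*|-e)_+\|\le\ep$ for all $n$. Consider the rows in
which the sum of the entries of $e$ exceeds $Cw_i^p$. The part of $w$ in
these rows has norm at most $(\|e\|/C)^{1/p}$. So for large $C$ the part
of each $Sy_n^*$ in them has norm at most $\ep$. Replacing $e$ by zero in
these rows, we may assume that
$$\sum_se(i,s)\le Cw_i^p\ \text{ for all }i,\qquad
\|(|Sy_n^*|-e)_+\|\le2\ep\ \text{ for all }n.$$

Now define a Hilbertian seminorm on $Y$ by
$$\nu(y)^2=\lim_\cU\sum_{i,s}e(i,s)\,w_i^{-2}\,(A_ky)(i,s)^2,$$
omitting the rows with $w_i=0$. By H\"older's inequality with exponent
$p/2$,
$$\nu(y)^2\le C\lim_\cU\sum_iw_i^{p-2}\|(A_ky)_i\|_\infty^2
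\le C\|w\|^{p-2}\|\bA y\|^2.$$
So $\nu$ is continuous, and $\nu(y_n)\to0$ by Lemma~\ref{large_p}. The
Cauchy--Schwarz inequality gives
$$\|g_nSy_n^*\|\le2\ep+\|g_ne\|\le2\ep+\|e\|^{1/2}\nu(y_n),$$
and $\ep$ was arbitrary.
\end{proof}

\subsection{}\label{lower_estimates}
Thus the pairing of two weakly null sequences is carried by rows in which
any fixed vector is negligible.

\begin{lemma}
Let $p\ne2$. The norm $\|\bA y\|$ on $Y$ satisfies a lower $p$-estimate,
and the norm $\|\bB y^*\|$ on $Y^*$ satisfies a lower $q$-estimate.
\end{lemma}

\begin{proof}
Let $\{y_n\}$ and $\{y_n^*\}$ be weakly null with $y_n^*(y_n)\to a$. Let
$z\in\cW$, $z'\in\cW'$ and $\ep>0$. Let $w$ be the flat element with
$w_i=\max(\|z_i\|_\infty,\|z_i'\|_1^{q-1})$. For $t>0$ denote by $\chi_n$
the indicator of the rows in which the $l_\infty$-norm of $\bA y_n$
exceeds $tw_i$. Then
$$\|\chi_nw\|\le\|\bA y_n\|/t,\qquad\|\chi_nz\|\le\|\chi_nw\|,\qquad
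\|\chi_nz'\|^q\le\|\chi_nw\|^p.$$
So we can fix $t$ such that, for all $n$,
\begin{equation}\label{negligible}
\|\chi_nz\|\le\ep\qquad\text{and}\qquad\|\chi_nz'\|\le\ep.
\end{equation}
Since $(1-\chi_n)|\bA y_n|\le|\bA y_n|\wedge tw$, Lemma~\ref{peaks} gives
\begin{equation}\label{carried}
\langle\chi_n\bA y_n,\ \chi_n\bB y_n^*\rangle\longrightarrow a.
\end{equation}

To prove the first estimate, let $y\in Y$ and let $\{y_n\}$ be weakly
null. We are free to pass to subsequences, so let $\|y_n\|\to a$. Take
norming functionals for the $y_n$, make them weakly convergent, and
subtract their limit. This gives a weakly null sequence with
$\|y_n^*\|\le2$ and $y_n^*(y_n)\to a$. Use the preceding paragraph with
$z=\bA y$, and with $z'$ such that $\|z'\|\le1$ and
$\langle z,z'\rangle=\|z\|$. By (\ref{carried}) and (\ref{negligible}),
$$\liminf_n\|\chi_n\bA(y+y_n)\|\ge a/2L-\ep.$$
Since $\langle\bA y_n,z'\rangle\to0$, pairing with $z'$ shows also that
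$$\liminf_n\|(1-\chi_n)\bA(y+y_n)\|
\ge\|\bA y\|-\ep\sup_n\|\bA(y+y_n)\|.$$
The $p$th powers of the two norms on the left add up to
$\|\bA(y+y_n)\|^p$. Letting $\ep\to0$ we get
$$\liminf_n\|\bA(y+y_n)\|^p\ge\|\bA y\|^p+(a/2L)^p.$$

For the second estimate start from $y^*$ and a weakly null $\{y_n^*\}$
with $\|y_n^*\|\to a$. By reflexivity choose a weakly null $\{y_n\}$ with
$\|y_n\|\le2$ and $y_n^*(y_n)\to a$. Take $z'=\bB y^*$ and let $z$ norm
$z'$. The same two inequalities, now in $\cW'$, give
$$\liminf_n\|\bB(y^*+y_n^*)\|^q\ge\|\bB y^*\|^q+(a/4L)^q,$$
as required.
\end{proof}

\subsection{}
It remains to dualize.

\begin{proof}[Proof of Proposition~\ref{estimates}]
Let $|\cdot|$ be a norm on $Y$ with a lower $p$-estimate, and let
$|\cdot|_*$ be its dual norm. Let $x^*\in Y^*$ and let $\{x_n^*\}$ be
weakly null. Passing to a subsequence, we may assume that $x^*+x_n^*$
attains its norm at $y+u_n$, where $|y+u_n|=1$ and $\{u_n\}$ is weakly
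null, and that $\|x_n^*\|\to a$ and $\|u_n\|\to b$. Then
$|y|^p+\gamma b^p\le1$. By H\"older's inequality,
$$\limsup_n|x^*+x_n^*|_*\le|x^*|_*|y|+ab
\le\bigl(|x^*|_*^q+\gamma^{-q/p}a^q\bigr)^{1/q}.$$
So $|\cdot|_*$ satisfies an upper $q$-estimate. Likewise, a lower
$q$-estimate on $Y^*$ yields an upper $p$-estimate on $Y^{**}=Y$. Both
lower estimates are supplied by Lemma~\ref{lower_estimates}.
\end{proof}

\section{Asymptotic $c_0$ spaces, concluding remarks}\label{last}

\subsection{}\label{tsirelson}
Injectivity can also be used when it is present in the asymptotic
structure. Tsirelson's original space $T^*$ is reflexive and isomorphic to
$T^*\oplus\mathbb R$. It has a $1$-unconditional basis, and there is a
constant $C$ such that any $N$ disjointly supported unit vectors,
vanishing on the first $N$ coordinates, span a space $C$-isomorphic to
$l_\infty^N$ (see [C-S.89]).

\begin{thm}
A Banach space is a coarse Lipschitz retract of $T^*$ if and only if it is
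isomorphic to a complemented subspace of $T^*$.
\end{thm}

\begin{proof}
Let $F:Y\to T^*$ and $G:T^*\to Y$ satisfy (\ref{FG}). The space $Y$ is
separable. It is reflexive, as is every Banach space which coarsely embeds
into $T^*$ [B-L-S.18]. Let $\iota:Y\to l_\infty$ be a linear isometric
embedding. Put
$$f(y)=\text{weak-}\lim_\cU k^{-1}F(ky),\qquad m_k(y)=k^{-1}F(ky)-f(y).$$
Then $f$ is $L$-Lipschitz, $f(0)=0$, and
$\|m_k(a)-m_k(b)\|\le2L\|a-b\|+c/k$.

Let $V\ni0$ be a finite subset of $Y$ and let $\ep>0$. For fixed $k$ put
$\rho=\max_{a\in V}|m_k(a)|$. Divide $[-1,1]^V$ into small cells, and
group the coordinates according to the cell containing
$(m_k(a)/\rho)_{a\in V}$. This shows that the vectors $m_k(a)$ lie within
$\ep/2$ of the span of at most $N$ disjoint vectors, where $N$ does not
depend on $k$. They tend weakly to zero along $\cU$. So for some
$k>c/\ep$ they lie within $\ep$ of the span of at most $N$ disjoint
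vectors vanishing on the first $N$ coordinates. Applying~\ref{extension}
in this span, we get a $2CL$-Lipschitz map $H:l_\infty\to T^*$ with
$\|H\iota a-m_k(a)\|\le(3C+1)\ep$ for $a\in V$.

The map $(x,\xi)\mapsto k^{-1}G(k(x+H\xi))$ from $T^*\oplus l_\infty$ to
$Y$ is Lipschitz up to the additive error $\ep$, with a constant depending
only on $C$ and $L$. For $a\in V$ it sends $(f(a),\iota a)$ to within
$((3C+1)L+2)\ep$ of $a$. Let $V$ increase to a dense set, let $\ep\to0$,
and take a pointwise weak limit along an ultrafilter. We obtain a
Lipschitz map $\Psi:T^*\oplus l_\infty\to Y$ with $\Psi(f(y),\iota y)=y$
for all $y$.

Since $Y$ is separable and $T^*$ is reflexive, $f$ has a G\^ateaux
derivative $A$ at some point $y_0$. The Lipschitz map
$$\Psi'(x,\xi)=\text{weak-}\lim_{j,\cU}\,
j\bigl(\Psi(f(y_0)+x/j,\ \iota y_0+\xi/j)-y_0\bigr)$$
satisfies $\Psi'(Ay,\iota y)=y$. By Fact~\ref{facts}(c) there are
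operators $B_1:T^*\to Y$ and $B_2:l_\infty\to Y$ such that
$B_1A+B_2\iota=I_Y$.

The operator $B_2\iota$ is compact, because $Y$ is reflexive and
$l_\infty$ has the Dunford--Pettis property. So $B_1A$ is a Fredholm
operator. It follows that a finite-codimensional subspace of $Y$ is
isomorphic to a complemented subspace of $T^*$. As $T^*\oplus\mathbb R$ is
isomorphic to $T^*$, the same is true of $Y$. The converse is obvious.
\end{proof}

To conclude that $T^*$ is determined by its coarse structure one would
need a substitute for the decomposition method used in~\ref{proof_main}.
We do not have one.

\subsection{}
For $p=2$, Section~\ref{linearization} still shows that every space
coarsely equivalent to $X_2$ is reflexive and has the bounded
approximation property, with approximating operators factoring uniformly
through boxes. The arguments of~\ref{proof_retract} and~\ref{proof_main}
also remain valid, so only Proposition~\ref{estimates} is missing. Our
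proof of it does not extend, since the conclusions of both
Lemma~\ref{small_p} and Lemma~\ref{large_p} fail for $Y=l_2$.

\end{document}
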